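\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,latexsym}
\usepackage[english]{babel}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\PP{{\mathbb P}}
\def\cA{{\cal A}}
\def\cB{{\cal B}}
\def\cC{{\cal C}}
\def\cD{{\cal D}}
\def\cE{{\cal E}}
\def\cF{{\cal F}}
\def\cG{{\cal G}}
\def\cH{{\cal H}}
\def\cK{{\cal K}}
\def\cN{{\cal N}}
\def\cO{{\cal O}}
\def\cQ{{\cal Q}}
\def\cV{{\cal V}}
\def\cW{{\cal W}}
\def\cl{{\mathfrak c}}
\def\Hom{{\rm Hom}}
\def\qHom{\overline{\rm Hom}}
\def\Kos{{\rm Kos}}
\def\res{{\rm res}}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{proposition}[subsection]{Proposition}
\newenvironment{proof}{\medskip\noindent{\bf Proof}}{\hfill$\Box$\medskip}

\title{Mutations of exceptional collections on toric varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

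\begin{document}
\maketitle

\begin{abstract}
Every run of the minimal model program on a smooth projective toric variety
yields a full exceptional collection. We show that, in any dimension, all these
collections lie in one orbit of the braid group. This orbit is compatible with
toric blow-ups, projective bundles, flips and flops.
\end{abstract}

\parindent=0pt
\parskip=4pt

\section{Introduction}
In 2006 Kawamata, \cite{kawamata}, proved that the derived category of a smooth
projective toric variety has a full exceptional collection. He obtained it by
following the variety through the minimal model program. The construction was
later recast in terms of geometric invariant theory by Ballard, Favero and
Katzarkov, \cite{BFK}, see also Halpern-Leistner, \cite{HL}. Let us describe it
in that form.

Let $T$ be a complex torus of rank $d$ with character lattice $L$, and let
$b_1,\ldots,b_N\in L$ lie in an open half-space of $L_\R$. We let $T$ act on
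$V=\C^N$ so that the coordinate $z_i$ is a section of the equivariant line bundle
$\cO(b_i)$. Put $\kappa=b_1+\cdots+b_N$. For $\theta\in L_\R$ define
$$V(\theta)=\Big\{z\in V\ \Big|\ \theta\in\sum_{z_i\ne0}\R_{\ge0}b_i\Big\},
\qquad X_\theta=[V(\theta)/T].$$
A {\it flat} is a subspace of $L_\R$ spanned by some of the $b_i$. A rational
subspace $K\ni\theta$ is called a {\it carrier} of $\theta$ if every flat which
contains $\theta$ contains $K$. Two cases have a name.
\begin{enumerate}
\item If $L_\R$ is a carrier we call $\theta$ {\it generic}. Then $X_\theta$ is a
smooth proper toric Deligne-Mumford stack, possibly empty, with canonical bundle
$\cO(-\kappa)$. Every smooth projective toric variety arises in this way.
\item If a hyperplane $H$ is a carrier of $\theta_0$ we speak of a {\it wall}.
Let $\lambda:L\to\Z$ be a surjective linear form which vanishes on $H$, with
$\lambda(\kappa)\ge0$. By $X_\pm$ we denote $X_\theta$ for $\theta$ close to
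$\theta_0$ and $\pm\lambda(\theta)>0$. The lattice $L\cap H$, the $b_i\in H$ and
the point $\theta_0$ define a generic quotient $Z$ by a torus of rank $d-1$. We
call it the {\it centre} of the wall.
\end{enumerate}
If the centre is empty, then $X_+=X_-$. Otherwise the passage from $X_+$ to $X_-$
is a flop when $\lambda(\kappa)=0$, and a step of the minimal model program when
$\lambda(\kappa)>0$. We write $D(X)$ for the bounded derived category of coherent
sheaves.

\begin{theorem}[Kawamata, Ballard-Favero-Katzarkov, Halpern-Leistner]\label{sod}
To each wall and each integer there corresponds a semiorthogonal decomposition
$$D(X_+)=\langle D(X_-),D(Z),\ldots,D(Z)\rangle$$
with $\lambda(\kappa)$ copies of $D(Z)$.
\end{theorem}

The integer gives the position of a so-called window, see Section \ref{windows}.
By crossing walls until the quotient is empty, and treating the centres in the
same way, we get a full exceptional collection on $X_\theta$. It depends on all
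the walls and windows that were chosen. The braid group acts on full exceptional
collections by mutations. An orbit under mutations and shifts will be called a
{\it mutation class}. The problem we deal with is whether the mutation class
depends on the choices.

This is the toric case of a conjecture of Kontsevich. It predicts that smooth
projective varieties carry canonical semiorthogonal decompositions, unique up to
mutation and compatible with blow-ups. We refer to Halpern-Leistner,
\cite{NMMP}, for a formulation in terms of stability conditions, and to
Katzarkov, Kontsevich, Pantev and Yu, \cite{KKPY}, for the counterpart in
cohomology.

For surfaces much is known. On a del Pezzo surface there is only one mutation
class, by Kuleshov and Orlov, \cite{KO}. Recently Elagin, Schneider and Shinder,
\cite{ESS}, constructed canonical decompositions for surfaces by going through
the Sarkisov links. In general one cannot appeal to transitivity of the braid
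group action, which fails in examples of Chang, Haiden and Schroll, \cite{CHS}.

For toric varieties of arbitrary dimension, Kite and Segal, \cite{KS}, proved a
Jordan-H\"older theorem: the factors which come out of Theorem \ref{sod}, with
their multiplicities, do not depend on the walls. This compares the factors but
not their embeddings. That the embeddings are related by mutations is what one
expects from mirror symmetry, where runs of the program should correspond to
degenerations of one Lefschetz fibration. See Ballard, Diemer, Favero, Katzarkov
and Kerr, \cite{BDFKK}, and Iritani, \cite{iritani}. As far as we know the
statement itself has remained open from dimension three on. We prove it.

\begin{theorem}\label{main}
There is a unique way to attach a mutation class $\cl(X_\theta)$ to all data
$T,V,\theta$ as above, with $\theta$ generic, such that
\begin{enumerate}
\item $\cl(X_\theta)$ is invariant under tensoring with $\cO(\chi)$ for all
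$\chi\in L$;
\item in each of the decompositions of Theorem \ref{sod}, including those with
$\lambda(\kappa)=0$, collections from $\cl(X_-),\cl(Z),\ldots,\cl(Z)$ concatenate
to a collection from $\cl(X_+)$.
\end{enumerate}
In particular, any two full exceptional collections on $X_\theta$ which are
obtained by crossing walls are related by mutations and shifts.
\end{theorem}

\begin{corollary}\label{varieties}
Every smooth projective toric variety has a canonical mutation class. It is
invariant under line bundles and under automorphisms of the fan. It is compatible
with Orlov's decompositions, \cite{orlov}, for toric projective bundles and for
blow-ups of orbit closures.
\end{corollary}

As in \cite{KS}, we reduce to the two ways around a point with a carrier of
codimension two. The weights then lie in a plane, and both ways can be described
inside one category, generated by the line bundles in a strip parallel to
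$\kappa$. In this strip the two ways correspond to two convex regions $A$ and $B$
(Sections \ref{strip} and \ref{oneside}). We slide $B$ upwards past $A$ and follow
the convex hull of their union. The main point, proved in Section \ref{boundary},
is that the lattice points on the edges of this hull always give a semiorthogonal
decomposition into known pieces. So each change is a mutation (Section
\ref{deform}). Section \ref{example} has a small example which may be read along
with the proof.

The idea of generating categories by the line bundles in a convex region, and of
removing boundary points with Koszul complexes, is not ours. See Van den Bergh
\cite{vdb}, Borisov and Hua \cite{BH}, \v Spenko and Van den Bergh \cite{SV}, and
Halpern-Leistner and Sam \cite{HLS}. In our situation the Koszul complexes need
not fit in the region, and Lemma \ref{support} is what replaces them.

We point out two limits of the result. It is about proper quotients only. And we
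do not claim that every full exceptional collection on a toric variety belongs to
the canonical class.

\section{Mutation classes}\label{classes}
In $\langle\cA,\cB\rangle$ we have $\Hom^*(\cB,\cA)=0$. The subcategory generated
by a set of objects is always taken closed under direct summands. The zero
category has the empty collection. For the basic facts on mutations we refer to
\cite{bondal} and \cite{BK}.

Let $\cC'\subset\cC$ be an admissible subcategory, $\cl'$ a mutation class on
$\cC'$ and $\cl''$ one on $\cC/\cC'$. We identify $\cC/\cC'$ with ${}^\perp\cC'$
and concatenate. This gives a class on $\cC$ which we denote by $\cl'*\cl''$. The
operation is associative.

\begin{lemma}\label{subset}
Let $\cE$ be a full exceptional collection in $\cC$ and $[\cE]$ its class.
\begin{itemize}
\item[i)] Let $\cE'$ be any subcollection. The other members of $\cE$ form a full
exceptional collection $\cE''$ in $\cC/\langle\cE'\rangle$, and
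$[\cE]=[\cE']*[\cE'']$.
\item[ii)] If $\cC=D(X_\theta)$ and $\cE=(\cE_1,\cE_2)$, then
$(\cE_2\otimes\cO(-\kappa),\cE_1)$ is a full exceptional collection in $[\cE]$.
\end{itemize}
\end{lemma}

\begin{proof}: For i), mutate the other members to the right through those of
$\cE'$. Up to shift this does not change their images in the quotient. For ii),
the left mutation of the last member through all the others is, up to shift, its
image under the Serre functor.
\end{proof}

\begin{lemma}\label{quotient}
\begin{itemize}
\item[i)] Suppose $\cC$ is generated by a semiorthogonal sequence
$\cA_1,\ldots,\cA_n$, and $\cN$ by thick subcategories $\cN_i\subset\cA_i$. Then
the categories $\cA_i/\cN_i$ embed fully faithfully in $\cC/\cN$ and remain
semiorthogonal.
\item[ii)] Suppose $\cC$ is an admissible subcategory of a category with finite
dimensional $\Hom^*$ and a full exceptional collection. If $\cN\subset\cC$ is
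thick and $\cC/\cN$ has finite dimensional $\Hom^*$, then $\cN$ is admissible.
\end{itemize}
\end{lemma}

\begin{proof}: In i) we can take $n=2$, and direct summands play no role. The
projections on $\cA_1$ and $\cA_2$ map $\cN$ to $\cN_1$ and $\cN_2$. So they
descend to the quotients together with their adjunctions, which gives both
statements. In ii) the category $\cC$ is saturated, \cite{BK}. Hence the quotient
functor has a left and a right adjoint, and its kernel is admissible.
\end{proof}

\section{Windows}\label{windows}
For a set $J$ of indices we write $b_J=\sum_{i\in J}b_i$ and $z_J=(z_i)_{i\in J}$.
Let $\Kos(J)$ be the Koszul resolution of the structure sheaf of $\{z_J=0\}$. Its
terms are the $\cO(-b_{J'})$ with $J'\subset J$, and those of its dual
$\Kos(J)^\vee$ are the $\cO(b_{J'})$. For an invariant open set $Y\subset V$ we
abbreviate $D([Y/T])$ to $D_T(Y)$. This category is generated by the $\cO(\chi)$.

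Let $\lambda$ be a linear form on $L_\R$. We put
$$J^\pm=\{i\ |\ \pm\lambda(b_i)>0\},\qquad
\eta^\pm=\sum_{i\in J^\pm}|\lambda(b_i)|,\qquad
V^\lambda=\{z_{J^+}=z_{J^-}=0\}.$$
Note that $\eta^+-\eta^-=\lambda(\kappa)$. Let $Y^\lambda=Y\cap V^\lambda$ and let
$M^\pm$ be its inverse image under the projection $\{z_{J^\pm}=0\}\to V^\lambda$.
These are vector bundles over $Y^\lambda$, and from the weights of the fibre
coordinates we read off
\begin{equation}\label{cohom}
H^*([M^\pm/T],\cO(\chi))=
\begin{cases}0&\text{if }\pm\lambda(\chi)>0,\\
H^*([Y^\lambda/T],\cO(\chi))&\text{if }\lambda(\chi)=0.\end{cases}
\end{equation}
The category $D_T(Y^\lambda)$ is the orthogonal sum of the subcategories
$D_T(Y^\lambda)_c$ generated by the $\cO(\chi)$ with $\lambda(\chi)=c$. Let $r_c$
be derived restriction to $Y^\lambda$ followed by projection on this summand. The
$c$ with $r_c(F)\ne0$ are the {\it weights} of $F$ along $Y^\lambda$. The
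following is the case of one stratum of \cite[Theorems 2.10 and 3.29]{HL}, in our
sign conventions.

\begin{theorem}[Halpern-Leistner]\label{window}
Suppose that $\lambda$ is rational and that $M^+$ is a closed subset of $Y$.
\begin{itemize}
\item[(a)] Suppose $c-c'<\eta^+$ for every weight $c$ of $F$ and $c'$ of $G$. Then
$\Hom^*(F,G)$ does not change under restriction to $Y\setminus M^+$.
\item[(b)] The objects with weights in a given half-open interval of length
$\eta^+$ form a subcategory which restricts equivalently to $D_T(Y\setminus M^+)$.
\end{itemize}
The same holds for $M^-$ and $\eta^-$, with $c'-c<\eta^-$ in (a).
\end{theorem}

Now consider a wall. Take $Y=V(\theta_0)$ and $\lambda$ as in the introduction.
Then $X_\pm=[(Y\setminus M^\pm)/T]$, and a twist by a character identifies
$D_T(Y^\lambda)_c$ with $D(Z)$. For a finite interval $I\subset\Z$ let $\cW(I)$ be
generated by the $\cO(\chi)$ with $\lambda(\chi)\in I$. If $|I|=\eta^\pm$ these
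bundles generate $D(X_\pm)$, because $\Kos(J^\pm)$ is exact on $X_\pm$. So in this
case $\cW(I)$ is the subcategory in (b), and $\cW(I)\cong D(X_\pm)$.

Let $\cK_c$ be generated by the $\Kos(J^-)^\vee\otimes\cO(\chi)$ with
$\lambda(\chi)=c$. Its objects vanish on $X_-$ and have weights in
$[c-\eta^-,c]$. By (\ref{cohom}) the functor $r_c$ is an equivalence
$\cK_c\to D(Z)$. The objects of $\cK_c$ are direct images of pullbacks from
$Y^\lambda$ to $M^-$, so $r_{c-\eta^-}$ agrees with $r_c$ on $\cK_c$ up to a twist
and a shift. For intervals $I_0\subset I$ with $|I_0|=\eta^-$ we find, again from
(\ref{cohom}),
\begin{equation}\label{windowsod}
\cW(I)=\langle\ldots,\cK_{e-1},\cK_e,\ \cW(I_0),\ \cK_{e+1},\cK_{e+2},\ldots\rangle.
\end{equation}
Here $I_0=(e-\eta^-,e]$ and the $\cK_c$ with $c,\,c-\eta^-\in I$ occur. The case
$I=(e-\eta^-,e+\lambda(\kappa)]$ is the decomposition meant in Theorem \ref{sod}.
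We call a mutation class {\it invariant} if it is preserved by all twists by
characters.

\begin{lemma}\label{onewall}
Suppose we are given invariant classes $\cl(X_-)$ and $\cl(Z)$. Then there are
classes $\cl(I)$ on $\cW(I)$, for all $I$ with $|I|\ge\eta^-$, which are compatible
with twists and have the following properties.
\begin{itemize}
\item[i)] If $|I|=\eta^-$, then $\cl(I)$ restricts to $\cl(X_-)$.
\item[ii)] Let $I'$ be $I$ minus an end point $c$, and $|I'|\ge\eta^-$. Then $r_c$
identifies $\cW(I)/\cW(I')$ with $D(Z)$, and $\cl(I)=\cl(I')*\cl(Z)$.
\item[iii)] If $\lambda(\kappa)>0$, all $\cl(I)$ with $|I|=\eta^+$ restrict to one
and the same invariant class on $X_+$.
\end{itemize}
\end{lemma}

\begin{proof}: The $\cK_c$ in (\ref{windowsod}) generate the kernel of the quotient
functor $\cW(I)\to D(X_-)$. Give each of them the class $\cl(Z)$, concatenate to
get a class $\cl'$ on the kernel, and put $\cl(I)=\cl'*\cl(X_-)$. By Lemma
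\ref{subset} this is the class obtained from (\ref{windowsod}), whatever $I_0$ is.
This proves i), and also ii) if we take $I_0\subset I'$.

For iii) let $c=\max I$ and $I'=I\cap(I-1)$. Then
$\cW(I)=\langle\cW(I'),\cK_c\rangle$ and
$\cW(I-1)=\langle\cK_c\otimes\cO(-\kappa),\cW(I')\rangle$. Restrict to $X_+$ and
apply Lemma \ref{subset} ii).
\end{proof}

In case iii) we say that the class on $X_+$ is {\it induced} by $\cl(X_-)$.

\section{The strip}\label{strip}
From here to the end of Section \ref{deform} we assume that {\it Theorem
\ref{main} holds for tori of rank less than $d$}, and that the $b_i$ span $L_\R$.
Fix a point $\theta_0$ with a carrier $K$ of codimension two such that
$\kappa\notin K$. Put $U=V(\theta_0)$. Since the good quotient of $U$ is
projective, $\Hom^*$ is finite dimensional in $D_T(U)$.

Choose coordinates $x,y$ on $L/(L\cap K)\cong\Z^2$ such that $\kappa$ maps to
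$(0,h)$ with $h>0$. We use the same letter for a character and for its image in
the plane. For $p\in\Z^2$ the symbol $\cO(p)$ stands for any $\cO(\chi)$ with
$\chi$ above $p$. Let
$$P=\{i\ |\ x(b_i)>0\},\qquad Q=\{i\ |\ x(b_i)<0\},\qquad
\eta=x(b_P)=-x(b_Q).$$
For $t\in\R$ put $\lambda_t=y+tx$. For $i\in P\cup Q$ define $t_i$ by
$\lambda_t(b_i)=x(b_i)(t-t_i)$. We write $P_{<t},P_t,P_{>t}$ for the $i\in P$ with
$t_i<t$, $t_i=t$, $t_i>t$, and similarly for $Q$. Apart from indices with
$x(b_i)=0$, the sets which belong to $\lambda_t$ are
\begin{equation}\label{updown}
J^+=P_{<t}\cup Q_{>t},\qquad J^-=P_{>t}\cup Q_{<t}.
\end{equation}

A cone spanned by weights which contains $\theta_0$ contains a neighbourhood of
$\theta_0$ in $K$. Therefore, for small $\theta$, the set $V(\theta_0+\theta)$
consists of the $z\in U$ for which $\theta\in\sum_{z_i\ne0}\R_{\ge0}b_i$ holds in
the plane. Let $s_1<\cdots<s_m$ be the values of the $t_i$ with $i\in P$. Let
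$X_0,\ldots,X_m$ be the quotients for the directions $\theta=(1,-s)$, where $s$
runs through the intervals into which the $s_k$ divide $\R$. Then $X_{k-1}$ and
$X_k$ are the positive and the negative side of a wall with linear form
proportional to $\lambda_{s_k}$. Call its centre $Z_k$. All other walls in the
half-plane $x>0$ have empty centre. We put $X_+=X_0$ and $X_-=X_m$. The half-plane
$x<0$ gives $X'_+$ and $X'_-$ in the same way. Notice that replacing $x$ by $-x$
interchanges $P$ and $Q$, and with them the two half-planes.

Fix an irrational number $\xi$. The {\it strip} is the set $\xi\le x\le\xi+\eta$.
For a subset $\Omega$ of the strip let $\cG(\Omega)\subset D_T(U)$ be generated by
the $\cO(p)$ with $p\in\Omega\cap\Z^2$. For the whole strip we write $\cG$. By
Section \ref{windows}, with $\lambda=x$, restriction gives
$$\cG\cong D_T(Y),\qquad Y=\{z\in U\ |\ z_P\ne0\}.$$
From now on $Y$ denotes this set. The quotients $X_\pm$ and $X'_\pm$ are the two
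sides of a wall with linear form $x$. As $x(\kappa)=0$, the window
$(\xi,\xi+\eta)$ gives equivalences $\Phi_\pm:D(X_\pm)\to D(X'_\pm)$. They commute
with the restrictions from $\cG$. We identify the categories by $\Phi_\pm$ and
denote these restrictions by $\res_\pm$. Our goal is the following.

\begin{proposition}\label{tworoutes}
Suppose we have invariant classes on $X_-$ and $X'_-$ which correspond under
$\Phi_-$. Then the classes which they induce, wall by wall, on $X_+$ and $X'_+$
correspond under $\Phi_+$.
\end{proposition}

For $u=(\alpha,\beta)\in\R^2$ we define three regions in the strip,
\begin{align*}
A&=(\xi,\alpha)+\sum_{i\in P}[0,1]\,b_i-\R_{\ge0}(0,1),\\
B&=(\xi,\beta)-\sum_{i\in Q}[0,1]\,b_i-\R_{\ge0}(0,1),\\
S&=S(u)=\text{the convex hull of }A\cup B.
\end{align*}
Each consists of the points on or below a concave polygonal line. By vertices and
edges we mean those of this line. An edge on which $\lambda_t$ is constant is said
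to have {\it type} $t$. The edges of $A$ are translates of the vectors $b_{P_t}$,
by increasing $t$, and those of $B$ are translates of the $-b_{Q_t}$. Every vertex
of $S$ is a vertex of $A$ or of $B$, and has $x\in\xi+\Z$. The interior of $S$ is
denoted by $S^\circ$. We have $S=A$ if $\alpha-\beta$ is large and $S=B$ if
$\beta-\alpha$ is large.

Let $I$ be an edge of $S$ of type $t$, on the line $\lambda_t=c$. Let
$\cW(I)\subset D_T(U^{\lambda_t})$ be generated by the $\cO(p)$ with $p\in I$. The
functor $r_c$ gives
$$r_I:\cG(S)\to\cW(I),$$
which kills the $\cO(p)$ with $p\in S\setminus I$. We define a class $\cl(I)$ on
$\cW(I)$. Let $Z_K$ be the quotient defined by $L\cap K$, the $b_i\in K$ and
$\theta_0$. If $t$ is not one of the $t_i$, then $\cW(I)$ is an orthogonal sum of
copies of $D(Z_K)$, one for each lattice point of $I$, and we give each the class
$\cl(Z_K)$. If $t$ is one of the $t_i$, the weights in the kernel of $\lambda_t$
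form data of rank $d-1$. For these $K$ is a wall with centre $Z_K$, and $\cW(I)$ is
a twist of one of the categories of Section \ref{windows}. The edge $I$ contains a
translate of $b_{P_t}$ or of $b_{Q_t}$. So if its line contains lattice points at
all, then $I$ has enough of them for Lemma \ref{onewall}, which provides $\cl(I)$.
If $I$ is the $k$-th edge of $A$ and contains lattice points, then restriction
gives $\cW(I)\cong D(Z_k)$. By Theorem \ref{main} in rank $d-1$ it takes $\cl(I)$
to $\cl(Z_k)$.

\section{The boundary of a region}\label{boundary}
In this section we identify $\cG$ with $D_T(Y)$. These are the compact objects in
the unbounded derived category of quasi-coherent sheaves on $[Y/T]$. By $\qHom$ we
denote the morphisms of all degrees in the quotient of the latter category by the
localizing subcategory generated by $\cG(A^\circ)$. On $\cG$ they agree with the
morphisms in $\cG/\cG(A^\circ)$, see \cite{neeman}.

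Let $v$ be a vertex of $A$ and choose $\tau$ such that $v$ is the only maximum of
$\lambda_\tau$ on $A$. Put $P'=P_{<\tau}$ and $P''=P_{>\tau}$. Call a lattice point
$q$ of the strip {\it low} if $\lambda_\tau(q)\le\lambda_\tau(v)$. We start with an
observation.
\begin{quote}
$(*)$ Let $q$ be low, $x(q)>x(v)$ and $J\subset P'$. Then $q-b_J$ is low, and if
$x(q-b_J)<x(v)$ it lies in $A^\circ$.
\end{quote}
The point lies in the strip because $x(v)=\xi+x(b_{P'})$, and it is low by
(\ref{updown}). For $t<\tau$ we have $\lambda_t(q-b_J)<\lambda_t(v-b_J)$, and
$v-b_J\in A$. So $q-b_J$ is strictly below the lines of all edges of $A$ to the
left of $v$. This proves $(*)$.

\begin{lemma}\label{support}
Let $p$ be low and $x(p)<x(v)$. Then $\qHom(\cO(p),F)=0$ in each of the following
cases,
\begin{itemize}
\item[i)] the cohomology of $F$ is supported on $C=\{z\in Y\ |\ z_{P'}=0\}$;
\item[ii)] $F=\cO(q)$, where $q$ is low and $x(q)>x(v)$.
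\end{itemize}
\end{lemma}

\begin{proof}: If $P''$ is empty there is nothing to prove. Let $\Omega$ be the
set of lattice points with $x<\xi+\eta$ which lie strictly below the lines of all
edges of $A$ to the right of $v$. It extends beyond the strip on the left. It
contains $p$ and the lattice points of $A^\circ$, and it is stable under
subtraction of $b_i$ for $i\in P'$. We claim that
\begin{equation}\label{trap}
\Kos(P')\otimes\cO(q)\in\cG(A^\circ)\qquad\text{for all }q\in\Omega.
\end{equation}
If $x(q)>x(v)$, all terms of this complex belong to points of $A^\circ$. Those to
the right of $v$ do so because they are in $\Omega$, the others by $(*)$. Now let
$x(q)<x(v)$. The complex $\Kos(P'')$ is exact on $C$. So $\Kos(P')\otimes\cO(q)$ is
generated by the $\Kos(P')\otimes\cO(q+b_J)$ with $\emptyset\ne J\subset P''$. We
have $\lambda_t(q)<\lambda_t(v)$ when $t$ is the type of the first edge to the
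right of $v$. Since $x(q)<x(v)$, the same holds for all larger $t$. As
$v+b_J\in A$, it follows that $q+b_J\in\Omega$. The claim follows by descending
induction on $x(q)$.

Let $F$ be as in i). By \cite{neeman} there is a triangle $F'\to F\to F''$, where
$F'$ is in the localizing subcategory generated by the objects (\ref{trap}) and
$F''$ is right orthogonal to them. Then $F''$ is again supported on $C$. We show,
by descending induction on $J\subset P'$, that
$$\Hom^*(\Kos(J)\otimes\cO(q),F'')=0\qquad\text{for all }q\in\Omega.$$
Suppose this holds for $J\cup\{j\}$, where $j\notin J$. Then multiplication by
$z_j$ maps the group for $J,q$ isomorphically to the group for $J,q-b_j$. So it
equals the direct limit over $q-nb_j$, $n\to\infty$. This limit is the same group
computed on the open set $z_j\ne0$, where $F''$ vanishes. This completes the
induction.

With $J=\emptyset$ we see that $F''$ is right orthogonal to $\cG(A^\circ)$ and to
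$\cO(p)$. By (\ref{trap}) the object $F'$ vanishes in the quotient. Hence
$\qHom(\cO(p),F)=\Hom^*(\cO(p),F'')=0$.

For ii) apply i) to $\Kos(P')\otimes\cO(q)$. By $(*)$ its terms other than $\cO(q)$
are either in $\cG(A^\circ)$ or of the same kind as $\cO(q)$ with smaller $x$. So we
can use induction on $x(q)$.
\end{proof}

\begin{lemma}\label{edgeA}
Let $I$ be the $k$-th edge of $A$ and let $p,q\in I$ be lattice points. Then
restriction gives an isomorphism
$\qHom(\cO(p),\cO(q))\to\Hom^*_{Z_k}(\cO(p),\cO(q))$.
\end{lemma}

\begin{proof}: Put $t=s_k$. Let $C\subset Y$ be the set where $z_i=0$ for all
$i\in P_{<t}\cup P_t$, and $j$ the inclusion of its complement. Call an object
{\it negligible} if $\qHom(\cO(p),\cdot)$ vanishes on it. By Lemma \ref{support},
for the right end point of $I$, objects supported on $C$ are negligible. Consider
the maps
$$\cO(q)\to\Kos(P_{<t})\otimes\cO(q)\to\Kos(J^+)\otimes\cO(q)\to
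F:=Rj_*j^*\big(\Kos(J^+)\otimes\cO(q)\big).$$
The cone of the first map is in $\cG(A^\circ)$, by $(*)$ for the left end point of
$I$. The cone of the third map is supported on $C$. The cone of the second map is
generated by objects $\Kos(P_{<t})\otimes\cO(q')$ with $\lambda_t(q')<\lambda_t(q)$.
Their tensor products with $\Kos(P_t)$ are supported on $C$. The extreme terms of
$\Kos(P_t)$ differ by $b_{P_t}$, the vector of $I$. So modulo negligible objects we
can move $q'$ along its level line of $\lambda_t$ until it lies vertically below
$I$. Then $\Kos(P_{<t})\otimes\cO(q')$ is in $\cG(A^\circ)$, again by $(*)$. Thus all
three cones are negligible.

On the support of $j^*\Kos(J^+)$ the condition $z\notin C$ reads $z_{P_t}\ne0$. So
this support is the set $M^+$ over $Y^{\lambda_t}$. By (\ref{cohom}) the object $F$
is right orthogonal to $\cG(A^\circ)$, and
$$\qHom(\cO(p),\cO(q))=\Hom^*(\cO(p),F)=\Hom^*_{Z_k}(\cO(p),\cO(q)).$$
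The identification of $\Hom^*(G,F)$ with $\Hom^*_{Z_k}(r_IG,\cO(q))$ is natural in
$G\in\cG(A)$ and takes the map $\cO(q)\to F$ to the identity. Hence our isomorphism
is the one given by restriction.
\end{proof}

\begin{proposition}\label{edges}
Let $S=S(u)$ and $\cQ=\cG(S)/\cG(S^\circ)$. For an edge $I$ of $S$ let
$\cQ_I\subset\cQ$ be generated by the $\cO(p)$ with $p\in I$. Then
\begin{itemize}
\item[i)] the $\cQ_I$ are semiorthogonal in a suitable order;
\item[ii)] $r_I:\cQ_I\to\cW(I)$ is fully faithful.
\end{itemize}
\end{proposition}

\begin{proof}: Let $v$ be a vertex of $S$ between two edges, and suppose it is a
vertex of $A$. Choose $\tau$ such that $v$ is the only maximum of $\lambda_\tau$ on
$S$. All lattice points of $S$ are then low. By Lemma \ref{support} ii) there are no
morphisms in $\cG(S)/\cG(A^\circ)$ from points left of $v$ to points right of $v$. By
Lemma \ref{quotient} i) the same holds in $\cQ$. If $v$ is a vertex of $B$ we find
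by symmetry that there are no morphisms in $\cQ$ from right to left. So the path
graph whose nodes are the edges of $S$ has an orientation such that non-zero
morphisms go along directed paths only. Any total order which refines it proves i).

Let $I$ have type $t$, left end point $v$ and right end point $w$. There are four
cases.

Suppose $v,w\in A$. Then $I$ is an edge of $A$. We have just seen that the points of
$S$ left of $v$, between $v$ and $w$, and right of $w$ generate three semiorthogonal
subcategories of $\cG(S)/\cG(A^\circ)$. To get $\cQ$ we divide by subcategories of the
outer two. So ii) follows from Lemma \ref{edgeA} and Lemma \ref{quotient} i). The
case $v,w\in B$ is symmetric.

Suppose $v\in B$ and $w\in A$. Then $v+b_J\in B$ for $J\subset Q_{<t}$, and
$w+b_J\in A$ for $J\subset P_{>t}$. Let $p\in I$ be a lattice point and
$\emptyset\ne J\subset J^-$. From (\ref{updown}) we get
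\begin{align*}
\lambda_s(p+b_J)&<\lambda_s(w+b_{J\cap P})\qquad\text{for }s>t,\\
\lambda_s(p+b_J)&<\lambda_s(v+b_{J\cap Q})\qquad\text{for }s<t.
\end{align*}
Moreover $\lambda_t(p+b_J)<\lambda_t(p)$, and $x(p+b_J)$ lies strictly between
$x(v+b_{J\cap Q})$ and $x(w+b_{J\cap P})$. Hence $p+b_J\in S^\circ$. So in $\cQ$ the
bundle $\cO(p)$ is isomorphic to $\Kos(J^-)^\vee\otimes\cO(p)$. By (\ref{cohom}),
applied on $U$, this complex is left orthogonal to $\cG(S^\circ)$, and its morphisms
to $\cO(q)$ with $q\in I$ are those from $\cO(p)$ to $\cO(q)$ in $\cW(I)$.

Finally suppose $v\in A$ and $w\in B$. Now $v-b_J\in A$ for $J\subset P_{<t}$, and
$w-b_J\in B$ for $J\subset Q_{>t}$. The same estimates give $q-b_J\in S^\circ$ for
lattice points $q\in I$ and $\emptyset\ne J\subset J^+$. We replace $\cO(q)$ by
$\Kos(J^+)\otimes\cO(q)$, which is right orthogonal to $\cG(S^\circ)$, and conclude
by (\ref{cohom}).
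\end{proof}

\section{The walls in one half-plane}\label{oneside}
We now relate the region $A$ to the walls between $X_+$ and $X_-$. Write $\lambda_k$
for $\lambda_{s_k}$, and $\eta_k^\pm,M_k^\pm$ for the corresponding data on $Y$. Then
$\eta_k^+-\eta_k^-=h$. The weights along $Y^{\lambda_k}$ will be called $k$-weights.
Let $c_k$ be the maximum of $\lambda_k$ on $A$.

When $A$ moves down, lattice points leave it at a discrete set of moments. At each
of them only one edge contains lattice points, since $\xi$ is irrational. By Lemma
\ref{edgeA} the quotient of two successive categories $\cG(\cdot)$ embeds in some
$D(Z_k)$, by a functor $r_c$. Every object of $\cG$ lies in the category of a high
translate of $A$. Going down from there we find
\begin{equation}\label{byweights}
\cG(A)=\{F\in\cG\ |\ \text{for all $k$, the $k$-weights of $F$ are }\le c_k\}.
\end{equation}

For regions $S'\subset S$ we define
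\begin{align*}
\cB(S,S')&=\{E\in\cG(S)\ |\ \Hom^*(E,\cG(S'))=0\},\\
\cW_S&=\{E\in\cG(S)\ |\ \res_+\text{ is bijective on }\Hom^*(G,E)
\text{ for all }G\in\cG(S)\}.
\end{align*}
Clearly $\res_+$ is fully faithful on $\cW_S$. We call $S$ {\it good} if
\begin{enumerate}
\item $\res_+:\cW_S\to D(X_+)$ is an equivalence,
\item $\cB(S,S-\kappa)$ is contained in $\cW_S$, and $\res_-$ induces an equivalence
$\cW_S/\cB(S,S-\kappa)\to D(X_-)$.
\end{enumerate}

\begin{proposition}\label{Agood}
The region $A$ is good and $\cG(A)=\langle\cG(A-\kappa),\cB(A,A-\kappa)\rangle$. The
translates between $A-\kappa$ and $A$ give a filtration of $\cG(A)/\cG(A-\kappa)$ by
admissible subcategories, with quotients $\cW(I)$. Let $\cl(A,A-\kappa)$ be the
product of their classes $\cl(I)$. Then an invariant class $\cl_-$ on $X_-$ induces
the class $\cl(A,A-\kappa)*\cl_-$ on $\cW_A\cong D(X_+)$.
\end{proposition}

\begin{proof}: First we describe $X_k$ inside $Y$. A point of $Y$ is unstable for
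the direction $(1,-s)$ if and only if some linear form is positive on $(1,-s)$ and
non-positive on all $b_i$ with $z_i\ne0$. Since $z_P\ne0$, this form is a positive
multiple of $\lambda_t$ with $t>s$, or of $-\lambda_t$ with $t<s$. In the first case
we can increase $t$ to the smallest $s_j$ with $z_{P_{s_j}}\ne0$. In the second case
we can decrease it to the largest one. Hence $X_k$ is the quotient of
$$Y\setminus(M_1^-\cup\cdots\cup M_k^-\cup M_{k+1}^+\cup\cdots\cup M_m^+).$$
These strata are disjoint. If we remove the $M_j^-$ by increasing $j$ and the $M_j^+$
by decreasing $j$, each is closed at the moment it is removed. Let
$\cW_k\subset D_T(Y)$ consist of the objects whose $j$-weights lie in
$$(c_j-\eta_j^+,\,c_j-h]\ \text{ for }j\le k,\qquad
(c_j-\eta_j^+,\,c_j]\ \text{ for }j>k.$$
By repeated use of Theorem \ref{window} we have $\cW_k\cong D(X_k)$. The inclusion
$\cW_k\subset\cW_{k-1}$ is the embedding of Theorem \ref{sod} for the $k$-th wall, as
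one sees by restricting to the open set of that wall.

The other factors for the $k$-th wall lift to subcategories
$\cV_{k,c}\subset\cW_{k-1}$, where $c\in\lambda_k(\Z^2)\cap(c_k-h,c_k]$. Generators
for them are found as follows. Take $\Kos(J^-)^\vee\otimes\cO(p)$, with
$\lambda_k(p)=c$, on the complement of $M_1^-\cup\cdots\cup M_{k-1}^-$. There it is
supported on $M_k^-$, so it has no $j$-weights for $j>k$. Extend it to $Y$ with
$j$-weights in $(c_j-\eta_j^+,c_j-h]$ for $j<k$. The result is in $\cW_{k-1}$, so it
is the required lift. We conclude that the objects of $\cV_{k,c}$ vanish on $X_-$,
that their $j$-weights are $\le c_j-h$ for all $j\ne k$, that their $k$-weights are
$\le c$, and that $r_c:\cV_{k,c}\to D(Z_k)$ is an equivalence.

Let $\cV$ be generated by all $\cV_{k,c}$, so that $\cW_0=\langle\cW_m,\cV\rangle$.
Move the region up from $A-\kappa$ to $A$. The steps correspond to the pairs $k,c$.
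By (\ref{byweights}) the category reached at the step $k,c$ contains $\cV_{k,c}$, and
by Lemma \ref{edgeA} it is generated by $\cV_{k,c}$ and its predecessor. So $\cG(A)$
is generated by $\cG(A-\kappa)$ and $\cV$.

The objects of $\cW_0$ have $j$-weights $>c_j-\eta_j^+=c_j-h-\eta_j^-$. Theorem
\ref{window} (a) for the $M_j^-$ shows that morphisms from $\cV$ to $\cG(A-\kappa)$
can be computed on $X_-$, where they vanish. Hence $\cV=\cB(A,A-\kappa)$. The same
theorem for the $M_j^+$, together with (\ref{byweights}), gives $\cW_0\subset\cW_A$.
Hence $\cW_0=\cW_A$, and $A$ is good.

The induced class is represented by a collection in $\cW_m$ of class $\cl_-$,
followed by collections of class $\cl(Z_k)$ in the $\cV_{k,c}$. The filtration by
translates is generated by subcollections of it. So the last statement follows from
Lemma \ref{subset} i).
\end{proof}

By symmetry Proposition \ref{Agood} holds for $B$ and the half-plane $x<0$.

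\section{Moving the region}\label{deform}
Write $u'<u$ if both coordinates of $u'$ are smaller than those of $u$. We call $u$
{\it regular} if there is no lattice point on the boundary of $S(u)$. Let $u'<u$ be
regular, $S'=S(u')$ and $S=S(u)$. Let $\gamma$ be a path from $u'$ to $u$ along which
both coordinates increase strictly. Each of the finitely many lattice points of
$S\setminus S'$ is on the boundary at exactly one moment. At such a moment we add
the edges one at a time, in any order. This gives a chain
\begin{equation}\label{chain}
\cG(S')=\cG_0\subset\cG_1\subset\cdots\subset\cG_n=\cG(S).
\end{equation}
Let $I_j$ be the edge added at step $j$. By Proposition \ref{edges} and Lemma
\ref{quotient} i), the functor $r_{I_j}$ embeds $\cG_j/\cG_{j-1}$ fully faithfully in
$\cW(I_j)$.

We can extend $\gamma$ at both ends so that it begins and ends with regions
$A-l\kappa$ and $A+l\kappa$, where $l$ is a large integer. By Proposition \ref{Agood}
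the category $\cG(A+l\kappa)$ has a semiorthogonal decomposition into $\cG(A-l\kappa)$
and a category $\cC$ with a full exceptional collection. Now apply Lemma
\ref{quotient} ii) to the images of our chain in $\cC$, from the top down. We find
that they are all admissible. Consequently
$$\cG(S)=\langle\cG(S'),\cB(S,S')\rangle,$$
and each $\cG_j/\cG_{j-1}$ is idempotent complete, hence equivalent to $\cW(I_j)$.
Likewise $\cQ_I\cong\cW(I)$ in Proposition \ref{edges}. So we can define the class
$$\cl_\gamma=\cl(I_1)*\cdots*\cl(I_n)\qquad\text{on}\qquad
\cG(S)/\cG(S')\cong\cB(S,S').$$
By Proposition \ref{edges} i) and Lemma \ref{subset} i) it does not depend on the
order in which simultaneous edges are added.

\begin{proposition}\label{path}
The class $\cl_\gamma$ depends only on $u$ and $u'$.
\end{proposition}

\begin{proof}: Our paths, parametrized by $[0,1]$, form a convex set. So it suffices
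to show that $\cl_{\tilde\gamma}=\cl_\gamma$ when $\tilde\gamma$ is uniformly close
to $\gamma$. Divide $[0,1]$ at regular moments of $\gamma$, so that each moment at
which lattice points are added lies in a short interval of its own. At the division
points both paths give the same sets of lattice points. So we can consider one short
interval. In it $\gamma$ adds all lattice points on the boundary of one region $R$ at
once, while $\tilde\gamma$ adds the same points through edges of regions $\tilde R$
close to $R$.

The vertices of all our regions have their $x$-coordinates in one finite set. So the
type of the edge above a given integer $x$ depends continuously on $u$. Hence an edge
of $\tilde R$ contains lattice points of at most one edge $I$ of $R$. Its type is then
close to the type $t$ of $I$. In particular it is equal to $t$ or different from all
$t_i$.

Fix an edge $I$ with lattice points and let $\ell$ be its line. There is just one
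moment at which $\ell$ supports $\tilde R$. At that moment $\tilde R\cap\ell$ is a
vertex or an edge $\tilde I\subset I$, and it contains a translate of $b_{P_t}$ or
$b_{Q_t}$. Afterwards $\tilde R\cap\ell$ is a growing interval, and the remaining
lattice points of $I$ enter through edges of types different from $t$ and from all
$t_i$. Each of these edges has one lattice point, category $D(Z_K)$ and class
$\cl(Z_K)$. So the lattice points of $I$ are filtered by intervals. We begin with
those of $\tilde I$ and then add end points one by one. By Lemma \ref{onewall} ii), or
trivially if $t$ is not one of the $t_i$, the product of the classes of these steps
is $\cl(I)$. Hence there is a collection $\cE_I$ of class $\cl(I)$ in
$\cQ_I\cong\cW(I)$ which is a concatenation of lifts of collections in the classes of
the steps. Note that the restriction functor of each step factors through $r_I$.

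By Proposition \ref{edges} i) the $\cE_I$ together form a full exceptional collection
$\cE$ in $\cG(R)/\cG(R^\circ)$. Its class is the contribution of our interval to
$\cl_\gamma$. Every member of the chain of $\tilde\gamma$ is generated by a
subcollection of $\cE$, and the objects added at a step map to a collection in the
class of that step. By Lemma \ref{subset} i), $[\cE]$ is also the contribution to
$\cl_{\tilde\gamma}$.
\end{proof}

We denote the class by $\cl(S,S')$, the parameters being understood. This agrees with
the notation of Proposition \ref{Agood}. For regular $u''<u'<u$ we have
\begin{equation}\label{additive}
\begin{split}
\cl(S,S'')&=\cl(S',S'')*\cl(S,S'),\\
\cl(S-\kappa,S'-\kappa)&=\cl(S,S')\otimes\cO(-\kappa).
\end{split}
\end{equation}
Fix a class $\cl_-$ on $D(X_-)$. For a good region $S=S(u)$ with regular $u$ we define
the class $\cl_S=\cl(S,S-\kappa)*\cl_-$ on $\cW_S\cong D(X_+)$.

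\begin{lemma}\label{step}
Let $u,u'$ be regular and $u-(h,h)<u'<u$. If $S$ is good, then so is $S'$, and
$\cl_{S'}=\cl_S$ on $D(X_+)$.
\end{lemma}

\begin{proof}: Put $\cB_1=\cB(S,S')$, $\cB_2=\cB(S',S-\kappa)$ and
$\cB_3=\cB_1\otimes\cO(-\kappa)$. Then
$$\cB(S,S-\kappa)=\langle\cB_2,\cB_1\rangle,\qquad
\cB(S',S'-\kappa)=\langle\cB_3,\cB_2\rangle.$$
Since $\cB_1\subset\cW_S$ we have $\cW_S=\langle\cD,\cB_1\rangle$ with
$\cD=\cW_S\cap\cG(S')$. Clearly $\cB_2\subset\cD\subset\cW_{S'}$. By Serre duality on
$X_+$,
\begin{equation}\label{serre}
D(X_+)=\langle\res_+\cB_3,\res_+\cD\rangle.
\end{equation}
We show that $\cB_3\subset\cW_{S'}$. Let $E\in\cB_3$. For $G\in\cG(S-\kappa)$ the
functor $\res_+$ is bijective on $\Hom^*(G,E)$, because $\cB_1\subset\cW_S$. For
$G\in\cB_2$ the group vanishes before restriction as $E\in\cG(S-\kappa)$, and after
restriction by (\ref{serre}). These $G$ generate $\cG(S')$.

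From (\ref{serre}) it now follows that $\cW_{S'}=\langle\cB_3,\cD\rangle\cong D(X_+)$.
The functor $\res_-$ kills $\cB_3$, and
$$\cW_{S'}/\cB(S',S'-\kappa)\cong\cD/\cB_2\cong\cW_S/\cB(S,S-\kappa)\cong D(X_-).$$
So $S'$ is good. Take a collection $\cE$ in $\cD$ of class $\cl(S',S-\kappa)*\cl_-$, and
$\cF$ in $\cB_1$ of class $\cl(S,S')$. By (\ref{additive}) and Lemma \ref{subset} i),
the class $\cl_S$ contains $(\cE,\cF)$ and $\cl_{S'}$ contains
$(\cF\otimes\cO(-\kappa),\cE)$. Lemma \ref{subset} ii) finishes the proof.
\end{proof}

\begin{proof} of Proposition \ref{tworoutes}. Start with a regular $u$ for which
$\alpha-\beta$ is so large that $S=A$. By Proposition \ref{Agood} this region is good
and $\cl_S$ is the class induced through the half-plane $x>0$. Regular parameters are
dense, so with each application of Lemma \ref{step} we can decrease $\alpha-\beta$ by
at least $h/2$. After finitely many steps we have $S=B$, and $\cl_S$ has not changed.
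By Proposition \ref{Agood} for $B$ it is the class induced through the half-plane
$x<0$.
\end{proof}

\section{Proof of the main theorem}\label{global}
\begin{proof} of Theorem \ref{main}. Uniqueness is clear, since $X_{\theta-s\kappa}$ is
empty for large $s$. For existence we use induction on $d$. When $d=0$ the quotient
is a point. We can assume that the $b_i$ span $L_\R$, as otherwise all generic
quotients are empty. Let $\cH$ be the set of flats which are hyperplanes. Every proper
flat is an intersection of members of $\cH$.

Let $\cH'$ consist of the members of $\cH$ which contain $\kappa$, and of the
hyperplanes $K+\R\kappa$ where $K$ is an intersection of members of $\cH$, of
codimension two, with $\kappa\notin K$. For every other intersection $K$ of codimension
at least two, $K+\R\kappa$ has codimension at least two. We discard these subspaces and
the intersections of two members of $\cH\cup\cH'$. This does not disconnect any open
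convex set.

If $\theta$ is on no member of $\cH\cup\cH'$, the ray $\theta-\R_{\ge0}\kappa$ crosses
the members of $\cH$ one at a time. Start at its far end with the empty collection and
apply Lemma \ref{onewall} iii) at each crossing. We get an invariant class $\cl_\theta$
on $X_\theta$, which is locally constant in $\theta$.

Now let $\theta$ lie on $H_0\in\cH'$. Its ray lies in $H_0$. Suppose a point $\theta_0$
of the ray lies on some $H\in\cH$ other than $H_0$. Then $\kappa\notin H$, and
$K=H\cap H_0$ is a carrier of $\theta_0$. Indeed, if a second such $H'$ contains
$\theta_0$, then $(H\cap H')+\R\kappa$ contains $\theta$ and so equals $H_0$, which gives
$H\cap H'=K$. At all other points $\theta_1$ of the ray, $H_0$ is a carrier. Fix a
window for $H_0$ and a vector $\nu\notin H_0$. We claim that at each $\theta_1$ the
corresponding equivalence takes $\cl_{\theta_1+\epsilon\nu}$ to
$\cl_{\theta_1-\epsilon\nu}$, for small $\epsilon>0$. This is trivial at the far end of
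the ray, and by Proposition \ref{tworoutes} it remains true when we pass a point
$\theta_0$. So it holds at $\theta$.

If $H_0\notin\cH$ the equivalence is the identity. Hence $\cl_\theta$ is constant on each
chamber of $\cH$, and we take it as $\cl(X_\theta)$. If $H_0\in\cH$ we have proved
property 2 for walls in $H_0$, which are those with $\lambda(\kappa)=0$. For a wall with
$\lambda(\kappa)>0$ we choose $\theta$ close to the wall. Then property 2 holds by
construction, and by Lemma \ref{onewall} iii) it holds for every window. For a wall
whose hyperplane is not in $\cH$ there is nothing to prove.
\end{proof}

\begin{proof} of Corollary \ref{varieties}. We define $\cl(X)$ by means of Cox's
presentation of $X$ as a quotient. An automorphism of the fan induces an automorphism
of these data, so it preserves $\cl(X)$ by uniqueness.

We check that other presentations give the same class. The generic $\theta$ with a
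given non-empty $V(\theta)$ are dense in an open convex cone, and the walls inside this
cone have empty centre. So $\cl(X_\theta)$ depends only on $V(\theta)$. Suppose that $z_j$
has no zero on $V(\theta)\ne\emptyset$ and that $b_j$ is primitive. Setting $z_j=1$
presents $X_\theta$ as a quotient by the torus $\ker b_j$. For $n\ge0$ we have
$V(\theta)\subset V(\theta+nb_j)$, with equality for generic $\theta+nb_j$ because both
quotients are proper. Far out in the direction $b_j$ the walls are those of the smaller
data. They have the same windows, and $z_j$ has no zero on their centres. By induction
on the rank and along a ray, both presentations give the same class. When $X_\theta$ is a
variety, the weights of the coordinates without zeros are part of a basis of $L$, and
removing these coordinates leads to Cox's presentation.

The blow-up of an orbit closure of codimension $r$ is a wall at which the non-zero values
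$\lambda(b_i)$ are $1$, taken $r$ times, and $-1$. Its centre is the orbit closure. With
$I_0=\{0\}$ the decomposition (\ref{windowsod}) is Orlov's, up to twists of the factors.
A toric projective bundle is a wall with $J^-=\emptyset$ whose centre is the base, and
the same holds. So the compatibilities follow from property 2.
\end{proof}

\section{An example, the blown up plane}\label{example}
Let $X$ be $\PP^2$ blown up in a point. Let $E$ be the exceptional curve, $F$ a fibre of
the ruling and $H=E+F$. The weights are $F,F,E,H$ and $\kappa=3F+2E$. We take
$\theta_0=0$ and the coordinates
$$F=(2,1),\qquad E=(-3,-1),\qquad H=(-1,0),\qquad\kappa=(0,1).$$
So $P$ consists of the two copies of $F$, with $t_i=-1/2$, and $Q$ of $E$ and $H$, with
$t_i=-1/3$ and $0$. The half-plane $x>0$ describes the ruling, and the half-plane $x<0$
the contraction to $\PP^2$. For $-1<\xi<0$ the strip has the four columns $x=0,1,2,3$.

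The region $A$ has the single edge $(4,2)$. Place it so that the highest lattice points
in the four columns are $(0,0),(1,0),(2,1),(3,1)$. These give the collection
$$(\cO(-H),\ \cO(-E),\ \cO,\ \cO(F)),$$
which consists of two twists of a collection on the base $\PP^1$.

The region $B$ has the edges $(3,1)$ and $(1,0)$. When $B$ emerges from $A$, the hull $S$
acquires an edge from a vertex of $B$ to the right end of $A$. Its type $t$ increases
from $-1/2$ to $0$. This is the case $v\in B$, $w\in A$ of Proposition \ref{edges}. As long
as $t<-1/3$ the set $J^-$ is empty, and the lattice points on this edge give line
bundles. For $t>-1/3$ the edge meets only the column $x=3$, and $J^-$ consists of $E$.
The point $(3,1)$ now gives the complex $\cO(-E)\to\cO$, that is $\cO_E$ up to shift.
Accordingly we have the two mutations
\begin{align*}
(\cO(-H),\cO(-E),\cO,\cO(F))&\ \sim\ (\cO(-H),\cO,\cO_E,\cO(F))\\
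&\ \sim\ (\cO(-H),\cO,\cO(H),\cO_E),
\end{align*}
the second of which comes from $0\to\cO(F)\to\cO(H)\to\cO_E\to0$. The last collection is
the one given by the contraction to $\PP^2$.

\end{document}
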